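\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathscr P}
\newcommand{\WW}{\mathscr W}
\newcommand{\VV}{\mathscr V}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title[Limit laws for a single trace]{Products of matrices with a given trace
and limit laws for reduced quadratic irrationals of a given length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the products of
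$\left[\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right]$ and
$\left[\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right]$ whose trace is
exactly $N$. As $N\to\infty$ through all integers, their large exponents form
a Poisson process. For the closed modular geodesics of one length this gives a
Fr\'echet law for the largest partial quotient, a stable law for the word
length, and a Cauchy law for the linking number with the trefoil. Sarnak and
Mozzochi had proved the last law on average over the length. The main step is
an effective mixing theorem of all orders along these geodesics. We use the
recent zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

Let
\[
A=\left[\begin{matrix}1&0\\1&1\end{matrix}\right],\qquad
B=\left[\begin{matrix}1&1\\0&1\end{matrix}\right].
\]
Words in $A$ and $B$ are the configurations of the spin chain of Kleban and
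\"Ozl\"uk \cite{KO}, in which the energy is the logarithm of the trace. Write
$\Phi(N)$ for the number of words of trace $N\geq3$. Asymptotic formulas for
$\sum_{3\leq n\leq N}\Phi(n)$ were proved with increasing precision in
\cite{KOPS}, by Boca \cite{Bo}, and by Ustinov \cite{Us}. The individual values
$\Phi(N)$ fluctuate with the class number of $N^2-4$; see \cite{Pe,Te}.

Here we ask what the words of one fixed trace look like. Put
\[
\WW(N)=\big\{(a_1,\dots,a_{2n})\in\N^{2n}:\ n\geq1,\
\Tr(B^{a_1}A^{a_2}\cdots B^{a_{2n-1}}A^{a_{2n}})=N\big\},
\]
and define $\ell\sim2\log N$ by $2\cosh(\ell/2)=N$. Apart from a negligible set
of proper powers, these tuples are the even periods of the reduced quadratic
irrationals of length exactly $\ell$, in the sense of Faivre \cite{Fa}. Modulo
even cyclic shifts they are the conjugacy classes of trace $N$ in $SL_2(\Z)$,
that is, the closed geodesics of length $\ell$ on the modular surface.

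\begin{thm}\label{T1.1}
Choose $(a_1,\dots,a_{2n})$ uniformly from $\WW(N)$, and let $N\to\infty$
through all integers. Then the points
\[
(-1)^{i+1}\,\ell/a_i\qquad(1\leq i\leq2n)
\]
converge in distribution to the Poisson process on $\R$ of intensity $3/\pi^2$.
\end{thm}

Let $U=a_1+a_3+\cdots$ and $V=a_2+a_4+\cdots$ be the numbers of letters $B$ and
$A$. Thus $U+V$ is the length of the chain and $U-V$ is its magnetization. The
latter is also the Rademacher symbol, which Ghys \cite{Gh} identified with the
linking number of the corresponding modular knot with the trefoil.

\begin{thm}\label{T1.2}
In the same limit the following hold.
\begin{enumerate}
\item[(i)] For $y>0$,
$\ \Prob(\max_i a_i\leq y\log N)\to\exp\big(-12/(\pi^2y)\big)$.
\item[(ii)] For $y\in\R$,
$\ \displaystyle\Prob\Big(\frac{U-V}{\ell}\leq y\Big)\to
\frac12+\frac1\pi\arctan\frac{\pi y}{3}$.
\item[(iii)] The variables $U/\ell-\frac3{\pi^2}\log\ell$ and
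$V/\ell-\frac3{\pi^2}\log\ell$ converge jointly to two independent stable
variables, each with characteristic function
\[
\exp\Big(\ii c_0\xi-\frac3{2\pi}|\xi|-\frac{3\ii}{\pi^2}\,\xi\log|\xi|\Big),
\]
where $c_0$ is an absolute real constant.
\end{enumerate}
Both theorems also hold for a uniformly chosen conjugacy class of trace $N$.
\end{thm}

Laws of this type go back to Doeblin \cite{Do} for random real numbers, and to
Hensley \cite{Hs} and Vardi \cite{Va} for rationals of bounded denominator.
Sarnak \cite{Sa} and Mozzochi \cite{Mo} proved (ii) for the classes of trace
\emph{at most} $N$, using the Selberg trace formula. For a single trace,
Duke's theorem \cite{Du} gives the mean frequencies of the partial quotients,
but we know of no earlier limit law for their fluctuations over a whole period.
The difficulty is that only $N^{1+o(1)}$ of the $N^{2+o(1)}$ words of trace at
most $N$ have trace $N$. Half of such a word essentially determines the other
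half, so the word cannot imitate a random one on more than half of its period.

We show that boundedly many places, spread over the whole period, are
nevertheless independent. Let $X=SL_2(\Z)\backslash SL_2(\R)$, with Haar
probability measure $m$, and let $g_s=\operatorname{diag}(e^{s/2},e^{-s/2})$.
Let $\mu$ be the probability measure obtained by choosing uniformly a closed
orbit in $\PP=\{x\in X:xg_\ell=x\}$, and then a point on it. Write $|s|_\ell$
for the distance from $s$ to $\ell\Z$, write $\|\phi\|$ for the bounded
Lipschitz norm defined in Section~2, and put $\Lambda=\log\ell$.

\begin{thm}\label{T1.3}
Fix $k\geq1$ and let $\Lambda^{6k+2}\leq w\leq\ell/4$. If
\begin{equation}\label{1.1}
w\leq|s_i-s_j|_\ell\leq\frac\ell2-w\qquad(1\leq i<j\leq k),
\end{equation}
then, for every bounded Lipschitz function $\phi$ on $X^k$,
\[
\int\phi(xg_{s_1},\dots,xg_{s_k})\,d\mu(x)=\int\phi\,dm^k
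+O_k\big(\|\phi\|\exp(-w/\Lambda^{6k})\big).
\]
\end{thm}

The case $k=2$ is an instance of the mixing conjecture of Michel and Venkatesh
\cite{MV}. Our treatment of it follows Linnik's ergodic method as developed in
\cite{ELMV,EMV}; the analogous range of shifts on the sphere is treated in
\cite{EMV}. For further work on that conjecture and its relatives see
\cite{Kh,BBK,BBR,RC}. The passage from pairs to $k$-tuples has a qualitative
antecedent in the joinings theorem of Einsiedler and Lindenstrauss \cite{EL},
which needs fixed split primes and gives no rate. Theorem~\ref{T1.1} needs
errors smaller than every power of $1/\ell$. We obtain them from a large
deviation inequality for averages over products of many split primes
(Lemma~\ref{L3.1}), whose exponent grows linearly with $k$.

We use one very recent result, from the preprint \cite{OAI}: \emph{no Dirichlet
$L$-function vanishes in $\Re s>7/8$}. It was also used to supply split primes
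in \cite{RC}. It enters only through \eqref{2.2} below. Independently of
\cite{OAI}, our theorems hold along any sequence of traces on which \eqref{2.2}
holds uniformly.

\section{Words in $A$ and $B$ and periodic lattices}

Throughout, $N$ is large, $D=N^2-4$, $G=SL_2(\R)$ and $\Gamma=SL_2(\Z)$. The
letters $c,C$ denote positive absolute constants, and $\tau$ is the divisor
function. Test functions are real. Implied constants may depend on $k$ and on
functions that are declared fixed.

We regard $X$ as the space of unimodular lattices $x=\Z^2g$ of row vectors.
Then $x\in\PP$ exactly when $\gamma=gg_\ell g^{-1}\in\Gamma$. This matches the
orbits in $\PP$ with the conjugacy classes of trace $N$. Let $h$ be their number.

We recall the classical coding by continued fractions (cf.\ \cite{Ser}). Let
$X'$ be the set of lattices with no nonzero vector on a coordinate axis. It is
invariant under the flow, has full measure, and contains $\PP$. For
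$v=(v_1,v_2)$ put
\[
H(v)=\frac1{v_1v_2},\qquad s(v)=\log\Big|\frac{v_2}{v_1}\Big|,
\]
so that $H(vg_s)=H(v)$ and $s(vg_s)=s(v)-s$. A nonzero vector $v$ of $x\in X'$
is a \emph{minimum} if no nonzero $v'\in x$ has $|v_1'|<|v_1|$ and
$|v_2'|<|v_2|$. Every primitive $v$ with $|H(v)|>2$ is a minimum. The minima
with $v_2>0$, ordered by $v_2$, form a sequence $v^{(i)}$ along which the sign
of $H$ alternates, and
\begin{equation}\label{2.1}
v^{(i+1)}=a_iv^{(i)}+v^{(i-1)},\qquad a_i\in\N,\qquad
a_i<|H(v^{(i)})|<a_i+2 .
\end{equation}
A unit interval contains $O(1)$ of the times $s(v^{(i)})$.

Number the minima so that $H(v^{(1)})>0$. If $x\in\PP$, then $g_{-\ell}$ shifts
them by an even number $2n$ of places. With
$M(a)=\left[\begin{smallmatrix}a&1\\1&0\end{smallmatrix}\right]$, the matrix
$M(a_{2n})\cdots M(a_1)$ is conjugate to $g_{-\ell}$, and its transpose is
$B^{a_1}A^{a_2}\cdots A^{a_{2n}}$. In this way the orbits in $\PP$ correspond
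bijectively to the elements of $\WW(N)$ modulo even cyclic shifts.

Let $\chi=\big(\frac D\cdot\big)$ and $P=\exp(\Lambda^2)$. The zero-free
half-plane and the explicit formula give
$\sum_{p\leq y}\chi(p)\ll y^{7/8}\log^2(Ny)$. Hence
\begin{equation}\label{2.2}
\sum_{p\leq y}\chi(p)\ll y^{9/10}\qquad(y\geq P).
\end{equation}
It follows that $L(1,\chi)\gg1/\log P$. The least solution of Pell's equation
for $D$ is $(N,1)$, so the class number formula gives
\begin{equation}\label{2.3}
h\geq\frac{2\sqrt D\,L(1,\chi)}\ell\gg\frac N{\ell\Lambda^2}.
\end{equation}
Call a prime \emph{good} if $P\leq p\leq2P$ and $\chi(p)=1$. By \eqref{2.2}
there are more than $\ell^2$ good primes. A \emph{level} is a product $Q\leq N$
of distinct good primes, possibly empty.

Let $X_Q\cong\Gamma_0(Q)\backslash G$ be the space of pairs $(x,x')$ with
$x\in X$ and $x'\subset x$ of index $Q$. Its degree over $X$ is $\asymp Q$, and
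we again write $m$ for its Haar probability measure. Fix a left-invariant
Riemannian distance on $G$. For $\phi$ on $X_Q^k$, let $\|\phi\|$ be the least
$K$ such that $|\phi|\leq K$ and
\[
|\phi(z_1u_1,\dots,z_ku_k)-\phi(z_1,\dots,z_k)|\leq K\max_i\dist(u_i,1).
\]

Suppose that $Qp$ is a level. For $z=(x,x')\in X_{Qp}$, let $x^{(d)}$ be the
intermediate lattice of index $d$ in $x$. The maps
\[
\pi z=(x,x^{(Q)}),\qquad \pi'z=p^{-1/2}(x^{(p)},x')
\]
from $X_{Qp}$ to $X_Q$ commute with $G$. We have
$\int f(\pi z)f'(\pi'z)\,dm=\langle f,T_pf'\rangle$, where $T_p$ is the Hecke
operator normalized by $T_p1=1$. By the bound of Kim and Sarnak \cite{KS},
\begin{equation}\label{2.4}
\|T_pf\|_2\leq2p^{-25/64}\|f\|_2\qquad\text{if }m(f)=0 .
\end{equation}

Each $x\in\PP$ is a module over $\mathscr O=\Z[T]/(T^2-NT+1)$, with $T$ acting
as $g_\ell$. For each good prime fix a factorization
$p\mathscr O=\mathfrak p\bar{\mathfrak p}$. Let $\mu_Q$ be the image of $\mu$
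under $x\mapsto(x,x\prod_{p\mid Q}\mathfrak p)$. This measure is flow invariant,
and its support is fixed pointwise by $g_\ell$. The map
$x\mapsto p^{-1/2}x\mathfrak p$ is a bijection of $\PP$ that commutes with the
flow, so it preserves $\mu$. Therefore
\begin{equation}\label{2.5}
\pi_*\mu_{Qp}=\pi'_*\mu_{Qp}=\mu_Q .
\end{equation}

Finally, let $\mathcal S(f)$ be the $L^2$-Sobolev norm of order one. Selberg's
eigenvalue bound \cite{Sel} and the decay of matrix coefficients \cite{CHH}
give, uniformly in $Q$,
\begin{equation}\label{2.6}
\int_{X_Q}f(z)f'(zg_s)\,dm=m(f)m(f')
+O\big(e^{-c|s|}\mathcal S(f)\mathcal S(f')\big).
\end{equation}

\begin{lem}\label{L2.1}
If $\phi$ is a function on $X_Q^2$ with $\|\phi\|\leq1$, then
\[
\int\phi(z,zg_s)\,dm=\int\phi\,dm^2+O(Qe^{-c|s|}).
\]
\end{lem}

\begin{proof}
For small $\delta$, the pairs $(x,x')$ in which $x$ has a nonzero vector shorter
than $\delta^{1/3}$ have measure $O(\delta^{2/3})$. For the complement take a
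partition of unity by $O(Q\delta^{-3})$ functions $f_i$, with bounded overlap
and derivatives $O(1/\delta)$, supported in $\delta$-balls with centres $z_i$.
Replacing $\phi$ by $\sum\phi(z_i,z_j)f_i\otimes f_j$ changes both integrals by
$O(\delta^{2/3})$. Since $(\sum\mathcal S(f_i))^2\ll Q\delta^{-5}$, the lemma
follows from \eqref{2.6} on taking $\delta$ to be a small power of $e^{-|s|}$.
\end{proof}

\section{Estimating averages over split primes}

Let $\Lambda^2\leq t\leq\ell/\Lambda^6$, and let $Q_0\leq e^t$ be a level. Put
$r=\lceil t\Lambda^3\rceil$, choose distinct good primes $p_1,\dots,p_r$ not
dividing $Q_0$, and set $Q_i=Q_0p_1\cdots p_i$ and $Q=Q_r$. Uniformly in these
choices,
\begin{equation}\label{3.1}
\log Q\sim r\log P\sim t\Lambda^5,\qquad Q=N^{o(1)},\qquad
\ell\,\tau(Q)\,e^{t\Lambda^4}=Q^{o(1)} .
\end{equation}
For a function $\phi$ on $X_{Q_0}^k$ define $\phi_i$ on $X_{Q_i}^k$ by
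\[
\phi_0=\phi,\qquad
\phi_i=\tfrac12(\phi_{i-1}\circ\pi+\phi_{i-1}\circ\pi'),
\]
where $\pi$ and $\pi'$ act on all $k$ coordinates at once. Then
$\|\phi_r\|\leq\|\phi\|$, and by \eqref{2.5}
\begin{equation}\label{3.2}
\int\phi_r(zg_{s_1},\dots,zg_{s_k})\,d\mu_Q
=\int\phi(zg_{s_1},\dots,zg_{s_k})\,d\mu_{Q_0}.
\end{equation}
The average $\phi_r$ has only $2^r=Q^{o(1)}$ terms. Nevertheless, the set on
which it is not small has measure at most a negative power of $Q$.

\begin{lem}\label{L3.1}
Suppose that $|\phi|\leq1$, and that $\phi$ has integral zero in each variable
for all values of the other variables. Then
\[
m^k\{|\phi_r|>e^{-2t}\}\leq Q^{-3k/8+o(1)} .
\]
\end{lem}

\begin{proof}
Fix all variables but one. In that variable $\phi_i$ has the form
$\frac12(f\circ\pi+f'\circ\pi')$, where $f,f'$ are restrictions of $\phi_{i-1}$
to fibres and have mean zero. By \eqref{2.4}, its squared $L^2$-norm is at most
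$\frac23\max(\|f\|_2^2,\|f'\|_2^2)$. So the mean square of $\phi_i$ on every
fibre is at most $(2/3)^i$.

Put $\sigma=\frac12e^{-2t}$, $F_i=\max(|\phi_i|-\sigma,0)$ and
$r_0=\lceil t\Lambda\rceil$. For $i\geq r_0$, the set $\{F_i>0\}$ meets every
fibre, in each of the $k$ directions, in a set of measure at most
\[
(2/3)^{r_0}\sigma^{-2}\leq P^{-k}.
\]
Let $i>r_0$, and let $f\in L^2(X_{Q_{i-1}}^k)$ vanish outside $\{F_{i-1}>0\}$.
If $E_j$ denotes integration in the $j$-th variable, the Cauchy--Schwarz
inequality gives $\|E_jf\|_2^2\leq P^{-k}\|f\|_2^2$. Write $T=T_{p_i}=E+T'$,
with $E$ the projection onto the constants. Then
\[
T^{\otimes k}=T'^{\,\otimes k}
+\sum_{j=1}^kT'^{\,\otimes(j-1)}\otimes E\otimes T^{\otimes(k-j)} .
\]
The $j$-th term of the sum is a contraction composed on both sides with $E_j$.
Together with \eqref{2.4} this gives
\begin{equation}\label{3.3}
\langle f,T^{\otimes k}f\rangle
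\leq\big(2^kP^{-25k/64}+kP^{-k}\big)\|f\|_2^2 .
\end{equation}

Let $R=(k\log P)^2=k^2\Lambda^4$. For $a,b\geq0$ we have
\begin{equation}\label{3.4}
\Big(\frac{a+b}2\Big)^R\leq P^{-k/2}(a^R+b^R)+e\,(ab)^{R/2}.
\end{equation}
Indeed, we may take $a=1+\delta$ and $b=1-\delta$ with $0\leq\delta\leq1$. If
$\delta\geq R^{-1/2}$, then $a^R\geq e^{\sqrt R/2}=P^{k/2}$. Otherwise
$(ab)^{R/2}\geq(1-1/R)^{R/2}\geq1/e$.

By convexity, $F_i\leq\frac12(F_{i-1}\circ\pi+F_{i-1}\circ\pi')$. Apply
\eqref{3.4}, integrate, and use \eqref{3.3} with $f=F_{i-1}^{R/2}$. As
$25/64>3/8$, we obtain
\[
\int F_i^R\,dm^k\leq P^{-3k/8}\int F_{i-1}^R\,dm^k\qquad(r_0<i\leq r).
\]
Hence $m^k\{|\phi_r|>2\sigma\}\leq\sigma^{-R}P^{-3k(r-r_0)/8}$. By \eqref{3.1}
this is $Q^{-3k/8+o(1)}$.
\end{proof}

\section{Estimating correlations along the period}

We need Linnik's basic lemma (cf.\ \cite{ELMV}) with a level, and with a power
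of $\ell$ in place of the usual $N^\eps$.

\begin{lem}\label{L4.1}
Let $Q\leq N^{1/10}$ be a level, let $1/N\leq\lambda\leq1/2$, and put
\[
\Omega_\lambda=\{u\in G:\ \tfrac12\leq u_{11}\leq2,\
|u_{12}|,|u_{21}|\leq\sqrt\lambda\}.
\]
Then
\[
\iint\#\{u\in\Omega_\lambda:z'=zu\}\,d\mu_Q(z)\,d\mu_Q(z')
\ll(\ell\tau(Q))^C\Big(\frac\lambda Q+\frac1N\Big).
\]
\end{lem}

\begin{proof}
Let the lattices under $z$ and $z'$ be $\Z^2g$ and $\Z^2gu$. They give matrices
$\gamma=gg_\ell g^{-1}$ and $\gamma'=gug_\ell u^{-1}g^{-1}$ in $\Gamma$, and
\[
j:=2-\Tr(\gamma^{-1}\gamma')=Du_{12}u_{21},\qquad|j|\leq\lambda D .
\]
For each $p\mid Q$ the two matrices preserve the same sublattice of index $p$,
and act on the quotient by the same scalar. So $\gamma^{-1}\gamma'$ has the
eigenvalue $1$ modulo $p$, and $Q\mid j$.

If $j=0$, then $\gamma$ and $\gamma'$ have a common eigenvector with the same
eigenvalue, and Galois conjugation gives $\gamma=\gamma'$. These terms
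contribute $O(\ell^C/h)$.

If $j\neq0$, then $|u_{12}u_{21}|\geq1/D$. Hence the $(s,s')\in\R^2$ with
$g_{-s}ug_{s'}\in\Omega_\lambda$ form a set of area $O(\ell)$. Also
$\langle\gamma\rangle$ has index $O(\ell)$ in its centralizer. Unfolding the
integrals along both orbits, we see that these terms contribute
\begin{equation}\label{4.1}
\ll\frac{\ell^C}{h^2}\sum_{0<|j|\leq\lambda D,\ Q\mid j}\mathscr N(j),
\end{equation}
where $\mathscr N(j)$ is the number of pairs $(\gamma,\gamma')$ with the given
$j$, up to simultaneous conjugation by $\Gamma$.

Fricke's identity gives $\det(\gamma\gamma'-\gamma'\gamma)=-J$, with
$J=j(j+D)\neq0$. So each pair generates $M_2(\Q)$, and pairs with the same $j$
are conjugate under $GL_2(\Q)$. Fix one pair. Then
$\mathscr N(j)\leq2\prod_p\#S_p$, where $S_p$ is the subtree of the
Bruhat--Tits tree at $p$ formed by the lattices stable under $\gamma$ and
$\gamma'$.

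If two vertices of $S_p$ are at distance $i$, the two matrices are
simultaneously triangular modulo $p^i$, and so $p^i\mid J$. Thus $S_p$ has
diameter at most $v_p(J)$, and is a point if $p\nmid J$. Choose a vertex at
which both matrices are scalar modulo the largest possible power $p^b$. There
write $\gamma=\alpha+p^b\gamma_0$ and $\gamma'=\alpha'+p^b\gamma_0'$, with
scalars $\alpha,\alpha'$. For $i>b$, a line modulo $p^i$ is fixed by
$\gamma,\gamma'$ exactly when its reduction modulo $p^{i-b}$ is fixed by
$\gamma_0,\gamma_0'$. So $S_p$ lies within distance $b$ of its subtree $S_p^0$
of lattices stable under $\gamma_0,\gamma_0'$.

If a vertex of $S_p^0$ had three neighbours in $S_p^0$, then $\gamma_0$ and
$\gamma_0'$ would be scalar modulo $p$ there, against the choice of $b$. Hence
$S_p^0$ is a path, and for $p\mid J$
\[
\#S_p\leq3p^b(v_p(J)+1)\leq p^b(v_p(J)+1)^3 .
\]
Moreover $p^{2b}\mid D$ and $p^{4b}\mid J$, which force $p^{2b}\mid j$. Since
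$(Q,D)=1$, the sum in \eqref{4.1} is
\[
\ll\sum_{f^2\mid D}f\sum_{0<|j|\leq\lambda D,\ Qf^2\mid j}
\tau(|j|)^3\,\tau(j+D)^3 .
\]
By the divisor bound, the terms with $f>N^{1/10}$ contribute $O(\lambda D/Q)$.
For $f\leq N^{1/10}$ write $j=Qf^2i$. The range of $i$ has length at least
$N^{2/3}$. The Cauchy--Schwarz inequality and Shiu's bound \cite{Sh} for the
means of $\tau(|i|)^6$ and $\tau(Qi+D/f^2)^6$ show that the inner sum is
$\ll(\ell\tau(Q)\tau(f))^C\lambda D/(Qf^2)$. Summing over $f$ and using
\eqref{2.3} finishes the proof.
\end{proof}

\begin{lem}\label{L4.2}
Let $t\geq\Lambda^2$, suppose that $S=\ell/2-t\Lambda^6\geq0$, and let
$Q_0\leq e^t$ be a level. Let $\psi(z)=\phi(zg_{s_1},\dots,zg_{s_k})$, where
$\phi$ is a function on $X_{Q_0}^k$ with $\|\phi\|\leq1$, and the $s_i$ lie in
an interval of length $S$. Then
\[
\mu_{Q_0}(\psi)=m(\psi)+O(e^{-t}).
\]
\end{lem}

\begin{proof}
By flow invariance we may assume $|s_i|\leq S/2$. Apply the averaging of
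Section~3 to the function $\frac12(\psi-m(\psi))$ of one variable, and call the
result $F$. Put $\delta=e^{-2t}$ and
\[
\Omega=\{u\in G:\ |u_{11}-1|\leq\delta,\
|u_{12}|,|u_{21}|\leq\delta e^{-S/2}\}.
\]
For $u\in\Omega$ we have $\dist(g_{-s_i}ug_{s_i},1)\ll\delta$, so
$F(zu)=F(z)+O(\delta)$.

Take $z$ with law $\mu_Q$ and $u$ uniform in $\Omega$. The density $\varrho$ of
$zu$ with respect to $m$ satisfies
\[
\|\varrho\|_2^2\ll\frac Q{\operatorname{vol}\Omega}
\iint\#\{u\in\Omega\Omega^{-1}:z'=zu\}\,d\mu_Q\,d\mu_Q .
\]
Here $\operatorname{vol}\Omega\asymp\delta^3e^{-S}$, and
$\Omega\Omega^{-1}\subset\Omega_\lambda$ with $\lambda=\frac12e^{-S}\geq Q/N$.
Lemma~\ref{L4.1} and \eqref{3.1} give $\|\varrho\|_2\leq Q^{o(1)}$. By
Lemma~\ref{L3.1} for one variable,
\[
|\mu_Q(F)|\ll\delta+\|\varrho\|_2\,m\{|F|>\delta\}^{1/2}
\ll\delta+Q^{-3/16+o(1)}\ll e^{-t}.
\]
Now use \eqref{3.2}.
\end{proof}

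Let $\lambda_1(x)$ be the length of a shortest nonzero vector of $x$. The
function $\log\lambda_1$ is Lipschitz, and $m\{\lambda_1\leq y\}\ll y^2$. So,
for $t$ as in the lemma,
\begin{equation}\label{4.2}
\mu\{\lambda_1\leq y\}\ll y^2+e^{-t}.
\end{equation}

Theorem~\ref{T1.3} is the case $Q_0=1$ of the next statement.

\begin{prop}\label{P4.3}
Let $t\geq\Lambda^2$ and $w=t\Lambda^{6k}\leq\ell/4$, and let $Q_0\leq e^t$ be
a level. If \eqref{1.1} holds and $\phi$ is a function on $X_{Q_0}^k$ with
$\|\phi\|\leq1$, then
\[
\int\phi(zg_{s_1},\dots,zg_{s_k})\,d\mu_{Q_0}=\int\phi\,dm^k+O_k(e^{-t}).
\]
\end{prop}

\begin{proof}
The times matter only modulo $\ell$, so the cases $k=1,2$ follow from
Lemmas~\ref{L4.2} and \ref{L2.1}. Let $k\geq3$ and argue by induction. The
difference $\phi-\prod_j(1-E_j)\phi$ is a signed sum of fewer than $2^k$
functions, each of norm at most $1$ and depending on at most $k-1$ variables.
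We may therefore assume that $\phi$ has integral zero in each variable.

Let $\nu$ be the law of $(zg_{s_1},\dots,zg_{s_k})$ under $\mu_Q$, with $Q$ as
in Section~3. By \eqref{3.2} it suffices to show that
$\nu\{|\phi_r|>e^{-t}\}\ll e^{-t}$. Put $\delta=e^{-2t}$ and
\[
\Theta=\min\big(1,\max(|\phi_r|/\delta-1,0)\big),\qquad\theta=E_k\Theta .
\]
Then $\theta$ depends on $k-1$ variables, and $\|\theta\|\leq1/\delta$. Apply
the induction hypothesis at level $Q$ with $t'=t\Lambda^6$. This is allowed,
since $Q\leq e^{t'}$ and $t'\Lambda^{6(k-1)}=w$. With Lemma~\ref{L3.1} and
\eqref{3.1} it gives
\begin{equation}\label{4.3}
\nu(\theta)\leq m^k\{|\phi_r|>\delta\}+O(\delta^{-1}e^{-t'})
\leq Q^{-3k/8+o(1)} .
\end{equation}

Suppose that $|\phi_r(z_1,\dots,z_k)|>e^{-t}$, and that the lattice under $z_k$
has $\lambda_1>e^{-t/2}$. Then the injectivity radius at $z_k$ is $\gg e^{-t}$,
so the $\delta$-ball about $z_k$ has measure $\gg\delta^3/Q$. We have $\Theta=1$
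when the last variable runs over this ball. Hence
$\theta(z_1,\dots,z_{k-1})\gg\delta^3/Q$. By \eqref{4.2}, \eqref{4.3} and
Markov's inequality,
\[
\nu\{|\phi_r|>e^{-t}\}\ll e^{-t}+Q^{1-3k/8+o(1)} .
\]
As $3k/8\geq9/8$, the right side is $O(e^{-t})$.
\end{proof}

\section{Estimating opposite pairs of large partial quotients}

Condition \eqref{1.1} excludes times that are almost half a period apart. For
these an upper bound is enough. Fix $K\geq1$, and call a primitive vector $v$
\emph{large} if $\ell/K\leq|H(v)|\leq K\ell$. Implied constants may now depend
on $K$.

We use Hooley's function $\Delta(n)=\max_u\#\{d\mid n:u<d\leq eu\}$. It
satisfies (see \cite{HT})
\[
\Delta(ab)\leq\tau(a)\Delta(b),\qquad
\Delta(n)\ll\int_0^1F_\theta(n)\,d\theta,\quad\text{where }
F_\theta(n)=\Big|\sum_{d\mid n}d^{\ii\theta}\Big| .
\]

\begin{lem}\label{L5.1}
For integers $0<|y|\leq N$ and for $N^{1/4}\leq Z\leq N$,
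\[
\sum_{|y'|\leq Z}\Delta(|y'^2-Nyy'+y^2|)\ll Z\,\ell^{4/\pi-1}\Lambda^C .
\]
\end{lem}

\begin{proof}
We use Henriot's bound \cite[Corollary 2 and the preceding remark]{Hn} in the
following form. Let $f$ be a monic irreducible quadratic polynomial of
discriminant $D_f$, with integer coefficients of size $Z^{O(1)}$ and with
$\rho(p)$ roots modulo $p$. If $F$ is multiplicative and $0\leq F\leq\tau$, then
\[
\sum_{|n|\leq Z}F(|f(n)|)\ll Z\prod_{p\mid D_f}\Big(1+\frac1p\Big)^C
\exp\sum_{p\leq Z}\frac{\rho(p)(F(p)-1)}p .
\]
In our case $D_f=Dy^2$, and $\rho(p)=1+\chi(p)$ for $p\nmid D_f$. The primes
dividing $D_f$ cost a factor $\Lambda^C$.

Take $F=F_\theta$ with $0<\theta\leq1$, so that $F(p)=|1+p^{\ii\theta}|$. The
terms involving $\chi(p)$ contribute $O(\log\Lambda)$ to the exponent, trivially
for $p\leq P$ and by \eqref{2.2} and partial summation for $p>P$. The mean of
$|1+e^{\ii u}|$ is $4/\pi$. We bound the primes $p\leq e^{1/\theta}$ trivially
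and use the prime number theorem for the rest. This gives
\[
\sum_{p\leq Z}\frac{|1+p^{\ii\theta}|-1}p
\leq\Big(\frac4\pi-1\Big)\log\ell+\Big(2-\frac4\pi\Big)\log\frac1\theta+O(1).
\]
Since $2-4/\pi<1$, integration over $\theta$ proves the lemma.
\end{proof}

\begin{lem}\label{L5.2}
Let $1\leq w\leq\ell^{1/10}$. The $\mu$-probability that $x$ contains large
vectors $v,v'$ with $|s(v')-s(v)-\ell/2|\leq w$ is $O(\ell^{-1/2})$.
\end{lem}

\begin{proof}
Attach to such a pair the integers
\[
q=\det(vg_\ell,v)=\frac{\sqrt D}{H(v)},\quad q'=\frac{\sqrt D}{H(v')},\quad
y=\det(v,v'),\quad y'=\det(vg_{-\ell},v').
\]
We have $y'-e^{\ell/2}y=-\sqrt D\,v_1v_2'$ and
$y'-e^{-\ell/2}y=-\sqrt D\,v_2v_1'$. Hence
\begin{equation}\label{5.1}
y'^2-Nyy'+y^2=qq',\qquad|q|\asymp N/\ell .
\end{equation}
Write $s(v')-s(v)=\ell/2+u$. The numbers $|v_1v_2'|$ and $|v_2v_1'|$ have
product $\asymp\ell^{-2}$ and ratio $e^{\ell/2+u}$. Therefore
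\begin{equation}\label{5.2}
|y|\asymp\sqrt N\,e^{u/2}/\ell,\qquad|y'|\asymp\sqrt N\,e^{-u/2}/\ell,\qquad
|u|\leq w .
\end{equation}

We count the orbits that give a prescribed triple $(y,y',q)$. Complete $v$ to a
basis $(v,v^*)$ of $x$ with determinant $1$. Then $vg_\ell=\alpha v-qv^*$ with
$\alpha\in\Z$, and the orbit is determined by $q$ and $\alpha\bmod q$. Moreover
\[
\alpha^2-N\alpha+1\equiv0,\qquad y'\equiv(N-\alpha)y\pmod q .
\]
So $d=(y,q)$ divides $y'$, and $\alpha$ is determined modulo $q/d$. For
$p\nmid D$ the quadratic congruence has at most two roots modulo any power of
$p$. This leaves at most $\tau(d)d_D$ orbits, where $d_D$ is the largest divisor
of $d$ composed of primes dividing $D$.

Write $(y,y')=d(y_1,y_1')$. By \eqref{5.1}, the number of orbits in question is
\[
\ll\sum_d\tau(d)^3d_D\sum_{y_1,y_1'}\Delta(|y_1'^2-Ny_1y_1'+y_1^2|).
\]
By \eqref{5.2}, the inner sum is restricted to
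$0<|y_1y_1'|\ll N/(\ell d)^2$, with $\log|y_1|$ in an interval of length $O(w)$
and $d|y_1|=N^{1/2+o(1)}$. Since $\sum_dd_Dd^{-3/2}=N^{o(1)}$, the divisor bound
shows that $d>N^{1/10}$ contributes at most $N^{19/20+o(1)}$. For
$d\leq N^{1/10}$ we sum over $y_1'$ by Lemma~\ref{L5.1}, and obtain
\[
\ll wN\ell^{4/\pi-3}\Lambda^C\sum_d\frac{\tau(d)^3d_D}{d^2}
\ll wN\ell^{4/\pi-3+o(1)} .
\]
After division by $h$, using \eqref{2.3}, the probability is at most
$w\ell^{4/\pi-2+o(1)}\ll\ell^{-1/2}$.
\end{proof}

\section{An application to the partial quotients of quadratic irrationals}

Fix a smooth $\beta\geq0$, supported in $[-1,1]$, with $\int\beta=1$. For
$x\in\PP$, let $\VV(x)$ be the set of its primitive vectors modulo sign and
modulo $g_\ell$. We begin with a law of large numbers.

\begin{lem}\label{L6.1}
Let $b$ be bounded and continuous on $\N\times(\R\setminus\{0\})$, and put
$\psi(x)=\sum_{i\in\Z}b(a_i,H(v^{(i)}))\,\beta(s(v^{(i)}))$. Then
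\[
\int\Big|\frac1\ell\sum_{i=1}^{2n}b(a_i,H(v^{(i)}))-m(\psi)\Big|\,d\mu\to0 .
\]
\end{lem}

\begin{proof}
The function $\psi$ is bounded and continuous on $X'$, and the sum equals
$\int_0^\ell\psi(xg_s)\,ds$. By periodicity, this integral is unchanged if
$\psi$ is replaced by $\psi^T=\frac1T\int_0^T\psi(\cdot\,g_s)\,ds$. So the
expression in the lemma is at most $\mu(|\psi^T-m(\psi)|)$. By
Lemma~\ref{L4.2} we have $\mu\to m$ weakly, and both measures are carried by
$X'$. The bound therefore tends to $m(|\psi^T-m(\psi)|)$, which tends to $0$ as
$T\to\infty$ by ergodicity.
\end{proof}

Taking $b=1_{H>0}$, we see that $n/\ell$ tends in mean to a positive constant.
An orbit corresponds to $n$ elements of $\WW(N)$, or to fewer if its class is a
proper power. There are $O(N^{1/2+\eps})$ proper powers, because the root has a
trace $N_0\leq\sqrt{N+2}$ determined by the exponent, and
$\Phi(N_0)\ll N_0^{1+\eps}$. Thus the distribution on orbits induced by
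$\WW(N)$ is within $o(1)$ of the uniform one in total variation. It suffices to
prove Theorems~\ref{T1.1} and \ref{T1.2} for $\mu$.

For fixed $f\in C_c^\infty(\R\setminus\{0\})$ and $1\leq Y\leq\ell$, put
\[
\psi_{f,Y}(x)=\sum_{\pm v}f(Y/H(v))\,\beta(s(v)),
\]
the sum being over the primitive vectors of $x$ modulo sign. For $x\in\PP$,
\[
\int_0^\ell\psi_{f,Y}(xg_s)\,ds=\sum_{v\in\VV(x)}f(Y/H(v)).
\]
In the coordinates $\kappa=v_1v_2$ and $s=s(v)$ we have
$dv=\frac12\,d\kappa\,ds$. So Siegel's mean value formula gives
\[
m(\psi_{f,Y})=\frac3{\pi^2Y}\int f .
\]
The summand is a fixed smooth function of $\sqrt Yv$ with compact support. Hence
$\|\psi_{f,Y}\|\ll1$ and $\mathcal S(\psi_{f,Y})\ll Y^{-1/2}$. Lemma~\ref{L4.2}
with $t=\Lambda^2$, and \eqref{2.6}, give for $\psi=\psi_{f,Y}$ and
$|s|\leq\ell/3$
\begin{equation}\label{6.1}
\begin{split}
\mu(\psi)&=m(\psi)+O(\ell^{-10}),\\
\int\psi(x)\psi(xg_s)\,d\mu&=m(\psi)^2+O(Y^{-1}e^{-c|s|}+\ell^{-10}).
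\end{split}
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1.1}]
By \eqref{2.1} we may replace the points of the theorem by the points
$\ell/H(v)$, $v\in\VV(x)$. If $|\ell/H(v)|\leq\eta$, then
$|vg_s|^2\leq4\eta/\ell$ for $|s-s(v)|\leq1$. By \eqref{4.2}, the probability of
a point in $[-\eta,\eta]$ is therefore $O(\eta)+o(1)$. So it is enough to use
test functions supported away from $0$.

Fix $k$ and a smooth $f$ with $0\leq f\leq1$, supported in
$\{1/K\leq|\xi|\leq K\}$. Fix a nonnegative
$f^+\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ on this set. Put
$w=\Lambda^{12k+2}$ and
\[
S_k=\sum_{\substack{v^1,\dots,v^k\in\VV(x)\\ \text{distinct}}}
\prod_{i=1}^kf\Big(\frac\ell{H(v^i)}\Big),\qquad
I_k(f)=\int\prod_{i=1}^k\psi_{f,\ell}(xg_{s_i})\,ds_1\cdots ds_k,
\]
where the integral is over the part of $(\R/\ell\Z)^k$ on which \eqref{1.1}
holds. This part has volume $(1+o(1))\ell^k$. Define $I_{2k}$ with the same
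$w$. Theorem~\ref{T1.3} gives
\begin{equation}\label{6.2}
\mu(I_k(f))\to\Big(\frac3{\pi^2}\int f\Big)^k,\qquad\mu(I_{2k}(f^+))\ll1 .
\end{equation}

Say that two distinct large elements of $\VV(x)$ \emph{conflict} if
$|s(v)-s(v')|_\ell$ is at most $w+2$ or at least $\ell/2-w-2$. Nonparallel
large vectors satisfy $1\leq|\det(v,v')|\ll\ell^{-1}e^{|s(v)-s(v')|/2}$, so
their times differ by at least $2\Lambda-O(1)$. By \eqref{6.1}, a conflict of
the first kind has probability at most
\[
\ell\int_\Lambda^{w+4}\!\!\int\psi_{f^+,\ell}(x)\,\psi_{f^+,\ell}(xg_s)\,d\mu\,ds
\ll\frac w\ell+e^{-c\Lambda}.
\]
Lemma~\ref{L5.2} handles the second kind. So some conflict occurs with
probability $O(\ell^{-c})$.

Let $M$ be the number of large elements of $\VV(x)$. Each conflicts with $O(w)$
others. If $M$ exceeds a suitable multiple of $w$, there are thus at least
$(M/2)^{2k}$ ordered $2k$-tuples of distinct large elements without a conflict.
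Each of them contributes $1$ to $I_{2k}(f^+)$. Hence $\mu(M^{2k})\ll w^{2k}$ by
\eqref{6.2}.

We always have $0\leq I_k(f)\leq S_k\leq M^k$, and $I_k(f)=S_k$ when there is
no conflict. By the Cauchy--Schwarz inequality,
\[
\mu(S_k-I_k(f))\ll w^k\ell^{-c/2}\to0 .
\]
Thus $\mu(S_k)\to(\frac3{\pi^2}\int f)^k$ for every $k$. The Bonferroni
inequalities now give
\[
\int\prod_{v\in\VV(x)}\big(1-f(\ell/H(v))\big)\,d\mu
\to\exp\Big(-\frac3{\pi^2}\int f\Big).
\]
This is the convergence of the Laplace functionals to that of the Poisson
process.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.2}]
Since $\ell\sim2\log N$, the limit in (i) is the probability that the Poisson
process has no point in $(-2/y,2/y)$.

For (iii), fix a smooth nonincreasing $\vartheta$ on $(0,\infty)$, equal to $1$
on $(0,1]$ and to $0$ on $[2,\infty)$. For fixed $0<\eta<1$ write
$U=U_0+U_1+U_2$, where
\[
U_1=\sum H\Big(\vartheta\Big(\frac H{\eta\ell}\Big)
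-\vartheta\Big(\frac H2\Big)\Big),\qquad
U_2=\sum H\Big(1-\vartheta\Big(\frac H{\eta\ell}\Big)\Big).
\]
Both sums run over the $v\in\VV(x)$ with $H=H(v)>0$, and only minima contribute.
By \eqref{2.1}, $U_0$ is a sum of the kind in Lemma~\ref{L6.1}. So $U_0/\ell$
tends in probability to a constant independent of $\eta$.

Define $f(1/y)=-y^2\vartheta'(y)$ for $y>0$, and $f=0$ on $(-\infty,0]$. Then
$\int f=1$ and
\[
U_1=\int_2^{\eta\ell}Z_Y\,dY,\qquad Z_Y=\int_0^\ell\psi_{f,Y}(xg_s)\,ds .
\]
Split $[0,\ell]$ into three equal intervals, and apply \eqref{6.1} on each. This
gives $\|Z_Y-3\ell/(\pi^2Y)\|_{L^2(\mu)}\ll\sqrt{\ell/Y}$. By Minkowski's
inequality,
\begin{equation}\label{6.3}
\Big\|\frac{U_1}\ell-\frac3{\pi^2}\log\frac{\eta\ell}2\Big\|_{L^2(\mu)}
\ll\sqrt\eta .
\end{equation}
We decompose $V$ in the same way, using the vectors with $H<0$. The constant
from Lemma~\ref{L6.1} is the same, because $m$ is invariant under
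$(v_1,v_2)\mapsto(-v_1,v_2)$.

By Theorem~\ref{T1.1}, $U_2/\ell$ and $V_2/\ell$ converge jointly to independent
copies of
\[
W_\eta=\sum_y y\,\big(1-\vartheta(y/\eta)\big),
\]
where $y$ runs over a Poisson process on $(0,\infty)$ of intensity
$\frac3{\pi^2}y^{-2}dy$. As $\eta\to0$, the variable
$W_\eta+\frac3{\pi^2}\log\eta$ converges in law. Up to a constant multiple of
$\ii\xi$, the logarithm of the limiting characteristic function is
\[
\frac3{\pi^2}\int_0^\infty\big(e^{\ii\xi y}-1-\ii\xi y1_{y\leq1}\big)
\frac{dy}{y^2}
=-\frac3{2\pi}|\xi|-\frac{3\ii}{\pi^2}\,\xi\log|\xi|
+\ii\xi\cdot\mathrm{const}.
\]
In view of \eqref{6.3}, letting first $N\to\infty$ and then $\eta\to0$ proves
(iii). The difference of the two limits has characteristic function
$e^{-3|\xi|/\pi}$, which proves (ii).
\end{proof}

\begin{remark}
About the collection of orbits we used only \eqref{2.3} and invariance under the
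ideals $\mathfrak p$. Both hold for the classes of primitive forms of
discriminant $D$. So the three theorems also hold for the geodesics and reduced
quadratic irrationals of discriminant exactly $N^2-4$, whether or not this
discriminant is fundamental.
\end{remark}

\begin{remark}
By Theorem~\ref{T1.2}(i), every large $N$ is the trace of a word whose exponents
are all $o(\log N)$. We do not reach the bounded exponents conjectured in
\cite{BK}. Nor do we obtain a Gaussian law for the period length $2n$. Our
approach to that would need an asymptotic formula at lags near $\ell/2$, where
Section~5 gives only an upper bound for large partial quotients.
\end{remark}

\end{document}
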